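\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cE{{\mathcal E}}
\def\zz{{\mathfrak z}}
\def\tf{{\mathfrak t}}
\def\la{\lambda}
\def\ga{\gamma}
\def\de{\delta}
\def\vp{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Dubrovin's conjecture for spherical varieties]{Dubrovin's conjecture for spherical varieties via action-angle variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
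\begin{document}
\begin{abstract}
We prove Dubrovin's conjecture, in the refined form of Gamma conjecture II, for all smooth projective spherical varieties. In particular they have full exceptional collections. The proof is a localization theorem for torus actions, which also covers GKM varieties and actions of complexity one with finitely many fixed points.
\end{abstract}
\maketitle

\section{The theorem}

\subsection{Gamma conjecture II}
Let $X$ be a smooth complex projective variety of dimension $n$ with only even cohomology. Let $\phi_a$ be a homogeneous basis of $H=H^*(X)$, and let $N=\dim H$. The quantum connection has a fundamental solution $S(\tau,z)$ with $z\partial_aS=-\phi_a\star S$ and $S\sim e^{-\tau/z}$ at large radius. Iritani \cite{I1} attaches to $F\in D^b(X)$ the flat section
$$\zz_F=(2\pi)^{-n/2}\,S\,z^{n/2-\deg}z^{c_1}\bigl(\widehat\Gamma_X\cup(2\pi i)^{\deg}\ch F\bigr),$$
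where $\deg$ is the complex degree.

Suppose that multiplication by the Euler field at $\tau$ has eigenvalues $u_1,\dots,u_N$ with $\im(e^{-i\vp}u_1)>\dots>\im(e^{-i\vp}u_N)$, and let $\psi_j$ be the normalized idempotents. Gamma conjecture II of Galkin, Golyshev and Iritani \cite{GGI} asks for a full exceptional collection $E_1,\dots,E_N$ such that
\begin{equation}\label{E:gamma}
e^{u_j/z}\zz_{E_j}\longrightarrow\psi_j\qquad(z\to0,\ |\arg z-\vp|<\pi/2+\epsilon).
\end{equation}
The Stokes matrix is then $(\chi(E_j,E_k))$, and the central connection matrix is given by the Gamma classes of the $E_j$. These are the quantitative parts of Dubrovin's conjecture \cite{D}.

\subsection{Torus actions}
A smooth projective variety is \emph{GKM} if some torus acts on it with finitely many orbits of dimension at most one.

\begin{theorem}\label{T:main}
Let a torus act on $X$ with finitely many fixed points. Suppose that for every subtorus of codimension one, each component of its fixed locus is GKM. Then:
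\begin{enumerate}
\item the big quantum product converges near the large radius limit and is generically semisimple;
\item $D^b(X)$ has a full exceptional collection;
\item Gamma conjecture II holds for $X$.
\end{enumerate}
\end{theorem}

The torus that makes a component GKM need not act on $X$, and $X$ need not be Fano.

\begin{cor}
These conclusions hold if $X$ is spherical, or GKM, or has an effective action of a torus of rank $n-1$ with finitely many fixed points.
\end{cor}
\begin{proof}
In each case there are finitely many fixed points and the components have dimension at most two. For spherical varieties this is due to Brion \cite[\S7]{Bri}. In the last case at most two tangent weights at a fixed point are proportional.

A surface with a $\C^*$-action with finitely many fixed points is an iterated blowup of $\PP^2$ or a Hirzebruch surface at isolated fixed points. These points are fixed by a maximal torus containing $\C^*$. So the surface is toric, and hence GKM.
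\end{proof}

\subsection{Action-angle variables}
Lam and Shimozono \cite{LS} obtain Schubert classes from Kostant's angle coordinates on the nilpotent Toda leaf, and ask how much of Schubert calculus is contained in the Toda lattice. We use all the leaves. The actions are the equivariant parameters $\la$, and the angles $\nu$ are the logarithms of the eigenvalues of the Seidel elements. They have a multivalued generating function $f$, with $\nu=\partial_\la f$. This structure exists for any torus action with finitely many fixed points. We show that the braid traced by the values of $f$ turns the Bia\l ynicki-Birula cells into the collection in \eqref{E:gamma}.

\begin{example}
Let $X=\PP^1$, with tangent weights $\pm\la$. The angles are the solutions of $2\sqrt q\sinh\nu=\la$, and $f=\la\nu-2\sqrt q\cosh\nu$. At $\la=0$ the values of $f$ are $\pm2\sqrt q$, the eigenvalues of $c_1\star$.
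\end{example}

The proof runs as follows. For a $\C^*$-action, the cells give an infinite exceptional collection of equivariant objects when $\la$ is not small. We mutate it along the braid of $f$. If the result is independent of the path, we say that the action has \emph{trivial monodromy}. In that case the collection stabilizes as $\la\to0$ and satisfies \eqref{E:gamma} (Section \ref{S:circle}). The difficulty is to show that certain Ext groups vanish, and not merely their Euler characteristics. The main step is the following.

\begin{theorem}\label{T:loc}
Let $T=\C^*\times\C^*$ act on $X$, each factor with finitely many fixed points. Suppose that for every one-dimensional subtorus $A$, the action of $T/A\cong\C^*$ on each positive-dimensional component of $X^A$ has trivial monodromy, for both choices of the isomorphism. Then the action of the first factor on $X$ has trivial monodromy.
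\end{theorem}

This is an extension theorem of Hartogs type. Values of $f$ collide along complex hypersurfaces. When we move a complex disc through the space of parameters, collisions can therefore enter it only through the boundary.

\begin{remark}
Gamma conjecture II was proved for Grassmannians in \cite{GGI,CDG}, for toric Fano manifolds in \cite{FZ}, for quadrics in \cite{HK}, and for del Pezzo surfaces and Milnor hypersurfaces in \cite{HKL1,HKL2}. For $G/P$, part (1) of Theorem \ref{T:main} is proved in \cite{LLYZ} and part (2) in \cite{SK}. For toric varieties part (2) is due to Kawamata \cite{Ka}. We use none of these results.
\end{remark}

\begin{remark}
Equivariant Stokes bases of $\PP^n$ were studied in \cite{TV}. Periodic mutations are a categorical form of the wall-crossing in \cite{GMN}, and the sections of Section \ref{S:sections} are a weak form of perverse schobers \cite{KS}. Our initial collections come from the windows of \cite{HL,BFK}.
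\end{remark}

\subsection{Further directions}
We do not know whether every $\C^*$-action with finitely many fixed points has trivial monodromy. By Proposition \ref{P:limit}, this would remove the hypothesis on subtori from Theorem \ref{T:main}.

\section{The spectral cover}

From now on a torus $T$ acts on $X$ with finitely many fixed points $w$. We regard its character lattice $M$ as a set of linear functions of $\la\in\tf$. Lift the $\phi_a$ to $H_T^*(X)$. A subscript $w$ denotes restriction to $w$, and $1_w$ is the corresponding idempotent.

Fix the class $\omega$ of an ample equivariant line bundle, which we may take in the span of the $\phi_a$. Fix an open ball $K\subset H$ and put
$$t=e^{-L},\qquad \cU=\omega\log t+K.$$
Throughout, $\tau\in\cU$, $\la$ lies in a bounded set, and $L$ is large.

\subsection{Convergence}
The equivariant flat sections are
$$\zz_F=(z/2\pi)^{n/2}\sum_wG_w\ch_w(F)\,S1_w,\qquad G_w=\prod_{\alpha\in\wt T_wX}z^{\alpha/z}\Gamma(1+\alpha/z).$$
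Here $\ch_w(F)$ is the character of the derived fibre at $w$, with $e^\mu$ evaluated at $e^{2\pi i\mu/z}$. The unitarity of $S$ and the reflection formula give
\begin{equation}\label{E:pair}
\bigl(\zz_E(e^{-\pi i}z),\zz_F(z)\bigr)=\chi_T(E,F),
\end{equation}
with the same evaluation.

We use two facts about formal series in $t$ and $\tau-\omega\log t$. First, by Givental \cite{Gi},
\begin{equation}\label{E:R}
S1_w=e^{-u_w/z}R_w,\qquad u_w=\tau_w+O(t),\qquad R=1+O(t),\qquad R|_{z=\infty}=1.
\end{equation}
The $u_w$ are canonical coordinates. The coefficients of $R$ are rational in $z$ and regular at $z=0$, and their poles are bounded rational multiples of tangent weights.

Second, by \cite[Theorem 3.14]{I2}, for each cocharacter $\xi$ we have $\zz_F(\la+z\xi)=\mathbb S_\xi\,\zz_F(\la)$. The shift operator $\mathbb S_\xi$ has coefficients polynomial in $(\la,z)$. At $z=0$ it is multiplication by an invertible class, the Seidel element. By \eqref{E:R} the eigenvalues of this class are $\exp\partial_\xi f_{w,\mu}$, where
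\begin{equation}\label{E:f}
f_{w,\mu}=-u_w+\sum_{\alpha\in\wt T_wX}(\alpha\log\alpha-\alpha)+2\pi i\mu,\qquad\mu\in M.
\end{equation}

The next lemma is analogous to the pole cancellation in \cite{AO}. Near a point where $\la/z=\xi$ we write $t^{-\omega_w/z}=t^{-\omega_w(\xi)}e^{-\omega_w(\la/z-\xi)\log t}$ and collect powers of $t$.

\begin{lem}\label{L:poles}
The coefficients of $\zz_F$ have no poles for $z\ne0$.
\end{lem}
\begin{proof}
The possible poles lie on rational hyperplanes, so it suffices to work near $\la=z\xi$ with $\xi$ rational. Let $g=\exp2\pi i\xi$ have order $m$. The cocharacter $m\xi$ defines an $X$-bundle over the stack $\PP(1,m)$, with an ordinary fibre $X$ over $0$ and the fibre $[X/\langle g\rangle]$ over $\infty$.

Count twisted stable maps of section class with one marking on the first fibre, one in the sector $X^g$ of the second, and any number of insertions of $\tau$. By properness this gives an operator $\mathbb S$ from the cohomology of $X^g$ to that of $X$, with coefficients polynomial in $(\la,z)$. A torus-fixed map consists of a constant section $w$ and a tree in each of the two fibres. The localization computation of \cite[Theorem 3.14]{I2}, which is the case $m=1$, therefore gives
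$$\mathbb S=S\circ\Pi\circ S_g^{-1}$$
up to a constant. Here $S_g$ is the block on the sector $X^g$ of the fundamental solution of $[X/\langle g\rangle]$, at the parameter $\la-z\xi$. The diagonal operator $\Pi$ is the contribution of the section:
$$\Pi_w=\prod_\alpha z^{c_\alpha}\frac{\Gamma(1+\alpha/z)}{\Gamma(1+\alpha/z-c_\alpha)},$$
where $c_\alpha$ is $\alpha(\xi)$ rounded to an integer.

The numbers $\Pi_w^{-1}G_w$ are the restrictions of a product of Gamma classes of the $g$-eigenbundles of $TX|_{X^g}$, with arguments near points of $(0,2)$. The $\ch_w(F)$ are the restrictions of the $g$-twisted Chern character of $F|_{X^g}$. Both classes are holomorphic near $\la=z\xi$, and so is $S_g$. Up to a power of $z$, the section $\zz_F$ is the image of their product under $\mathbb S\circ S_g$.
\end{proof}

\begin{prop}\label{P:conv}
The quantum product and the Seidel elements converge for $\tau\in\cU$ and bounded $\la$. Each $\zz_F$ is holomorphic there, and is locally uniformly $O(e^{C/|z|})$ as $z\to0$ with bounded argument. If $T=\C^*$ and $\la$ lies in a fixed annulus, then $R^{\pm1}$ are bounded for $\la/z$ in a sector around the imaginary axis.
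\end{prop}
\begin{proof}
Choose $\xi$ with finitely many fixed points, and take $\la$ in a thin conical neighbourhood of a circle $\{s\xi:|s|=r\}$. The poles of $R$ lie in two thin bounded sectors $\Sigma_\pm$ around the rays $\pm s\R_+$.

For each sector let $F_w$ be the structure sheaf of the closure of the cell at $w$ whose normal weights are those with $\re(\alpha/z)<0$. The $F_w$ form a basis of $K_T(X)$. By the reflection formula, $D_w=G_w\ch_w(F_w)$ has no zeros or poles in the sector. So Lemma \ref{L:poles} says that $R(1+V)$ has no poles there, where $V_{ww}=0$ and
$$V_{vw}=e^{(u_w-u_v)/z}\,G_v\ch_v(F_w)/D_w\qquad(v\neq w).$$
A nonzero entry has $\re((\omega_w-\omega_v)/z)>0$.

Treat $u-\omega\log t$ as a bounded independent variable. Stirling's formula gives $V=O(e^{(C-cL)/|z|})$ on $\partial\Sigma_\pm$. The Riemann--Hilbert problem with jump $1+V$ and value $1$ at infinity thus has a unique bounded solution, which tends to $1$ as $t\to0$. Replacing $\log t$ by $\log t+2\pi i$ amounts to tensoring $K_T(X)$ with a line bundle, so the solution outside $\Sigma_\pm$ is holomorphic at $t=0$.

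Its Taylor series is $R$. Indeed $V$ contributes only positive powers of $t$ at each pole, so the principal parts of each coefficient are determined by the earlier coefficients. The coefficient of $1/z$ in $S^{-1}1$ now expresses $\tau=u+O(t)$ as a convergent series, which we invert.

This proves all assertions for such $\la$. These $\la$ include the distinguished boundaries of arbitrarily large polydiscs. The product and the Seidel elements have coefficients polynomial in $\la$, so they converge inside by the maximum principle. Then $S$ converges by its differential equation, and $\zz_F$ is holomorphic by Lemma \ref{L:poles}. Its bound extends by the maximum principle.
\end{proof}

\subsection{Strands}
The spectrum of the quantum product is a branched cover of degree $N$ of the space of $(\tau,\la)$. The Seidel elements define a map $\chi$ from it to $\tf^*/2\pi iM$. A \emph{strand} is a pair $\ga=(y,\nu)$, where $y$ is a point of the cover and $\nu\in\tf^*$ lifts $\chi(y)$. Strands are counted with multiplicity, so they form $N$ free $M$-orbits. Put
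$$f_\ga=\nu(\la)-\cE(y),\qquad\cE=c_1^T+\sum_a(1-\deg\phi_a)\tau_a\phi_a.$$
By homogeneity this is the analytic continuation of \eqref{E:f}. Hence
\begin{equation}\label{E:df}
f_{\ga+\mu}=f_\ga+2\pi i\mu(\la),\qquad df_\ga=\nu(d\la)-\sum_a\phi_a(y)\,d\tau_a.
\end{equation}
A \emph{collision} is a parameter at which two strands have the same value of $f$.

At $t=0$ the cover is unramified where no tangent weight vanishes. If all $|\alpha(\la)|\ge\epsilon$, it is therefore unramified for $|t|\le c\epsilon^C$. Applying the Schwarz lemma to $t\partial_tu_w=\omega(y)$ gives
\begin{equation}\label{E:classical}
u_w=\tau_w+O(e^{-L/2})\qquad\text{if all }|\alpha(\la)|\ge L^{-3}.
\end{equation}

\begin{lem}\label{L:Z}
Let $T$ have rank two, let $A$ be a one-dimensional subtorus, and let $Z$ be a component of $X^A$. For $\la$ near a nonzero point $\la_0$ of the Lie algebra of $A$, the continuations of the $f_{w,\mu}$ with $w\in Z$ are the functions
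$$f_Z+2\pi i\mu+\bigl(\text{values of $f$ for $(Z,T/A)$ at the parameter $\tau_Z$}\bigr).$$
Here $f_Z=L\omega_w+O(1)$ and $\tau_Z=\omega|_Z\log t+O(1)\in H^{>0}(Z)$ are holomorphic in $(\tau,\la)$. The map $\tau\mapsto\tau_Z(\tau,\la_0)$ is a submersion.
\end{lem}
\begin{proof}
The restriction to $Z$ of the $J$-function $zS^{-1}1$ lies on Givental's cone of $Z$, twisted by the inverse Euler class of the normal bundle \cite{Gi,Bro}, \cite[\S4]{I3}. Quantum Riemann--Roch \cite{CG} identifies this cone with the untwisted one. It does so by an operator that is a series regular at $z=0$ times $\exp(-z^{-1}\sum(\beta\log\beta-\beta))$, the sum being over the Chern roots of the normal bundle. These results are proved by localization for $A$ and by Grothendieck--Riemann--Roch, so they hold $T$-equivariantly.

A point of the untwisted cone has the form $zS_Z(\tau_Z)^{-1}v$ with $v$ regular at $z=0$. Restricting to $w$ and using \eqref{E:R}, we obtain
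$$u^Z_w(\tau_Z)=u_w-\sum(\beta\log\beta-\beta)_w,\qquad \tau_Z=\tau|_Z-\sum(\beta\log\beta-\beta)+O(t).$$
The coefficients of this formal series are holomorphic near $\la_0$. On a small circle around the line $\C\la_0$, the first equation determines a convergent $\tau_Z$ by the implicit function theorem. The maximum principle gives convergence inside.

We absorb the scalar part of $\tau_Z$ into $f_Z$. The last assertion holds because restriction to $Z$ is surjective at $\la_0$, by the localization theorem.
\end{proof}

The proof of the next lemma uses a variant of the flow along Seidel elements in \cite{I2}.

\begin{lem}\label{L:ss}
For generic $\tau\in\cU$, the eigenvalues of $\cE$ at $\la=0$ are distinct.
\end{lem}
\begin{proof}
We may take $T=\C^*$. By \eqref{E:f} and \eqref{E:classical} there is $\tau_0$ at which $\chi$ is a different function of $\la$ on each sheet. Regard $\chi$ as a class. By the Cauchy--Kovalevskaya theorem we can solve
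$$\partial_\epsilon\tau=-\chi\star\exp_\star(-\partial_\la\tau),\qquad\tau(0,\la)=\tau_0,$$
where derivatives are taken in the basis $\phi_a$. By \eqref{E:df}, $g=f(\tau(\epsilon,\la),\la)$ satisfies $\partial_\epsilon g=e^{\partial_\la g}$.

Along characteristics $p=\partial_\la g$ is constant, $\dot\la=-e^p$, and $g-\la p$ has derivative $e^p$. Hence the $N$ values of $g(\epsilon,0)$ are $\epsilon\chi(y)-\cE(y)$, where $y$ runs over the points of the cover at $\tau_0$ with $\la(y)=\epsilon\chi(y)$. (The identity passes from generic $\la$ to $\la=0$ by continuity.) These points are distinct for small $\epsilon\neq0$, and the derivative of the value in $\epsilon$ is $\chi(y)$. If two values agreed identically, then two sheets would have the same $\chi$.
\end{proof}

\section{Exceptional collections from fixed points}

Let $D=D^b_T(X)$, and write $\Hom^\bullet$ for the graded space of morphisms in $D$. Objects are considered up to shift, and $\langle\ \rangle$ denotes the thick subcategory generated.

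\subsection{Orthogonalization}
A \emph{collection} is a totally ordered family of exceptional objects $E_\ga$ that generates $D$, with $\Hom^\bullet(E_\ga,E_\de)=0$ for $\ga>\de$. Each object has a finite \emph{support}, the set of $\ga$ that occur in its semiorthogonal decomposition. Write $\ga\prec\de$ if $\ga\neq\de$ and there is a chain of nonzero morphism spaces from $E_\ga$ to $E_\de$.

Let $E'$ be a collection for a second order $<'$ on the same set. We call $E'$ the \emph{orthogonalization} of $E$ if $\langle E_\de:\de\le'\ga\rangle=\langle E'_\de:\de\le'\ga\rangle$ for all $\ga$.

A \emph{norm} is a shift-invariant real function $h$ on nonzero objects such that $h(F\oplus G)=\max(h(F),h(G))$, and such that $h$ of a cone is at most the maximum over the other two terms.

\begin{lem}\label{L:orth}
\begin{enumerate}
\item[(a)] If $E'$ is the orthogonalization of $E$, then each of $E_\ga$ and $E'_\ga$ has support in $\{\de:\de\le'\ga,\ \de\ge\ga\}$ with respect to the other collection. Each collection determines the other.
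\item[(b)] If every set $\{\de:\ga\prec\de,\ \de<'\ga\}$ is finite, then the orthogonalization exists, and it modifies $E_\ga$ only by members of this set.
\item[(c)] If a norm takes distinct values on a collection, then $h(F)$ is the largest of its values on the support of $F$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\de$ be the $<$-least element of the support of $E'_\ga$. Then $\Hom^\bullet(E'_\ga,E_\de)\ne0$, which excludes $\de<'\ga$. So $\de=\ga$. Conversely, the $<'$-largest element of the support of $E_\ga$ outside the given set could not cancel. Thus $E$ and $E'$ also span the same subcategories on $<$-upper sets. A collection is determined by its upper flag, and also by its lower flag.

(b) Mutate $E_\ga$ through the finite set.

(c) The norm of a cone equals the maximum whenever the other two norms differ.
\end{proof}

\subsection{Frames}
From now on collections are indexed by strands, and $E_{\ga+\mu}=E_\ga\otimes\mu$. The \emph{height} of $\ga$ in direction $\theta\in\R$ is
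$$y_\theta(\ga)=\re(e^{-i\theta}f_\ga).$$
A collection is \emph{adapted} to $\theta$ if $\ga\prec\de$ implies $y_\theta(\ga)<y_\theta(\de)$. This is an open condition, since only finitely many morphism spaces are nonzero modulo $M$. A parameter is \emph{generic} if the strands have distinct heights in the directions under consideration.

Braids act on collections by the usual \emph{crossing rule}. When the heights of $\ga$ and $\de$ cross with $f_\de\in f_\ga+\R_+ie^{i\theta}$, the object $E_\de$ is kept and $E_\ga$ is mutated through it. We shall often use the following observation.
\begin{itemize}
\item[($*$)] Suppose that $E$ stays adapted to $\theta$ along a path, and that $\theta-\pi<\vp<\theta$. Then the flag $\langle E_\ga:y_\vp(\ga)\le y\rangle$ changes by the crossing rule for $\vp$.
\end{itemize}
Indeed, at such a crossing $y_\theta(\ga)<y_\theta(\de)$. So $(E_\ga,E_\de)$ is an exceptional pair modulo the objects of lower $\vp$-height.

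A \emph{frame} of direction $\theta$ at a parameter $p$ consists of the following $M$-equivariant data:
\begin{enumerate}
\item a partition of the strands near $p$ into finite blocks $B$, on each of which $f$ has a single value at $p$;
\item subcategories $D_B$ that generate $D$, such that $\Hom^\bullet(D_B,D_{B'})\ne0$ implies $B=B'$ or $y_\theta(B)<y_\theta(B')$ at $p$;
\item for generic $p'$ near $p$, an exceptional collection generating $D_B$, indexed by $B$ in order of height, which is single-valued in $p'$ and obeys the crossing rule.
\end{enumerate}
A frame gives an adapted collection at each generic nearby point. After refining the blocks and perturbing $\theta$, it gives a frame at every nearby point.

\subsection{Windows}
Let $\sigma:M\to\R$ be linear and nonzero. We assume that it is a real multiple of a cocharacter, or else that it vanishes on no tangent weight. Let $Z$ run over the components of its fixed locus. Let $N_Z$ be the normal bundle of the Bia\l ynicki-Birula stratum over $Z$ whose tangent weights have $\sigma\ge0$. Strata in its closure have smaller $\sigma(\omega_Z)$. Given real numbers $c_Z$, put
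$$h_Z^+(F)=c_Z+\max\sigma(\wt F|_Z),\qquad h_Z^-(F)=c_Z-\sigma(\det N_Z)+\min\sigma(\wt F|_Z).$$

\begin{theorem}[\cite{HL,BFK}]\label{T:window}
\begin{enumerate}
\item[(a)] If $\Hom^\bullet(F,G)\ne0$, then $h_Z^-(F)\le h^+_Z(G)$ for some $Z$. The same holds on an open union of strata.
\item[(b)] There are fully faithful functors $\Psi$ from the summands of $D^b_T(Z)$ of fixed $\sigma$-weight $m$ to $D$. They commute with twists by $M$, and their images generate $D$. The restriction $\Psi G|_Z$ has top part $G$, and $h^\pm_Z(\Psi G)=c_Z+m$. If $Z'\ne Z$ and $\Psi G|_{Z'}\ne0$, then $\sigma(\omega_{Z'})<\sigma(\omega_Z)$ and
$$h^+_{Z'}(\Psi G)\le c_Z+m<h^-_{Z'}(\Psi G).$$
\end{enumerate}
\end{theorem}

The references treat rational $\sigma$. Their proof also applies to our irrational $\sigma$, for which the $Z$ are points. Part (a) bounds the weights of local cohomology along the strata. For (b), extend $G\otimes\det N_Z$ over its stratum and then across each later stratum. At each step remove the extreme weights by taking cones with twists of the structure sheaf of that stratum. Each cone replaces a weight by weights at least $\min|\sigma(\alpha)|$ further towards the window, so the process stops.

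\subsection{Classical frames}
Let $T$ have rank one or two. In rank two, keep $\la$ away from $0$. We call a parameter \emph{classical} if all $|\alpha(\la)|>L^{-3}$. The strands are then given by \eqref{E:f}. In direction $\vp$ we label them by $(w,\mu)$, using the branches $\arg\alpha(\la)\in[\vp-\pi,\vp+\pi]$. Define a norm, continuous in $\vp$, by
$$h_\vp(F)=\max\{y_\vp(w,\mu):\mu\in\wt F|_w\}.$$

\begin{lem}\label{L:convex}
We have $h_\vp''+h_\vp\ge0$ as a distribution in $\vp$. This persists under small changes of the numbers $u_w$.
\end{lem}
\begin{proof}
In rank two we may assume by continuity that $\la$ is not a complex multiple of a real vector. The function $h_\vp(F)$ is locally a maximum of sinusoids, except at directions $\vp$ where some $\sigma(\alpha):=e^{-i\vp}\alpha(\la)$ is real. These $\alpha$ vanish on a subtorus $A$ of codimension one.

Let $(w,\mu)$ attain the maximum at such a direction, and let $Z$ be the component of $X^A$ containing $w$. Let $G$ be the summand of $F|_Z$ on which $A$ acts by $\mu$. For $v\in Z^T$ with $\omega_v\ne\omega_w$, equations \eqref{E:f} and \eqref{E:classical} give
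$$y_\vp(v,\mu)-y_\vp(w,\mu)=(L+O(\log L))\,\sigma(\omega_v-\omega_w).$$
Here we use that the terms coming from the normal bundle are restrictions of one class on $Z$. By maximality, $G$ vanishes at every $v$ with $\sigma(\omega_v-\omega_w)>0$.

Apply Theorem \ref{T:window}(a) to the identity of $G$, on the union of the strata of these points and of $w$. We get weights $\mu_1,\mu_2$ of $G|_w$ with $\sigma(\mu_1)\le\sigma(\mu_2+\rho)$, where $\rho$ is the sum of the $\sigma$-negative weights of $T_wZ$. Both weights attain the maximum.

Up to a common constant, the term $(w,\mu_1)$ has left derivative $2\pi\sigma(\mu_1)$. Because the branches jump, $(w,\mu_2)$ has right derivative $2\pi\sigma(\mu_2+\rho)$. So the corner is convex.
\end{proof}

\begin{prop}\label{P:classical}
At a classical parameter, for all but countably many $\theta$, there is a frame $E$ of direction $\theta$ with one-element blocks, such that $h_\vp(E_\ga)=y_\vp(\ga)$ for $\theta-\pi\le\vp\le\theta$ at all nearby parameters.
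\end{prop}
\begin{proof}
Choose $\theta$ so that $\sigma(\mu)=\re(2\pi ie^{-i\theta}\mu(\la))$ vanishes on no tangent weight, and so that equal heights occur only at collisions. Apply Theorem \ref{T:window} with $c_w=y_\theta(w,0)$, and put $E_{w,\mu}=\Psi(\mu)$. Comparing branches gives
$$h_\theta=\max_wh^+_w,\qquad h_{\theta-\pi}=-\min_wh_w^-.$$
Thus $h_\theta(E_\ga)+h_{\theta-\pi}(E_\ga)=0$. This sum is the integral of $\sin(\theta-\vp)$ against $h''+h$ over $(\theta-\pi,\theta)$. By Lemma \ref{L:convex}, $h_\vp(E_\ga)$ is a single sinusoid there. Only $\ga$ attains the maximum at $\theta-\pi$, so this sinusoid is $y_\vp(\ga)$.

Suppose that a weight $(v,\mu')$ at another fixed point also attains the maximum at $\theta$. Then it collides with $\ga$. Move $f_{v,\mu'}$ slightly in the direction $-ie^{i\theta}$ by changing $u_v$. The $\theta$-heights are unchanged, so the previous paragraph still applies. But now $y_\vp(v,\mu')>y_\vp(\ga)$ just below $\theta$, a contradiction.

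So the inequalities in Theorem \ref{T:window}(b) are strict. They persist at nearby parameters, and by part (a) the collection is adapted.
\end{proof}

We call these frames and their collections \emph{classical}. By Lemma \ref{L:orth}(c), the classical collection for $\theta'\in(\theta-\pi,\theta)$ is the orthogonalization of the one for $\theta$. By ($*$), classical collections obey the crossing rule.

\section{Circle actions}\label{S:circle}

Let $T=\C^*$ and $s=2\pi i\la$, so that $f_{\ga+1}=f_\ga+s$. Put
$$\cP=\cU\times\{|s|<2,\ \re s>0\}.$$
On $\cP$ the heights in direction $0$ are discrete. So the crossing rule transports collections along paths that avoid collisions. The action has \emph{trivial monodromy} if the transport of the classical collection is single-valued on $\cP$, for every $\omega$ and $K$ and all large $L$.

In that case transport gives a frame, of small positive direction, at every point of $\cP$. Since $K$ is arbitrary, the choice of lifts $\phi_a$ does not matter. By homogeneity the same holds for any direction $\theta$ on the half-disc $\re(e^{-i\theta}s)>0$.

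\subsection{Asymptotics}
Let $E$ be adapted to $\theta$ on a connected open set $U$ of parameters over which the cover is unramified. Here $s=0$ is allowed. Let $Y$ be the matrix with columns $e^{-f_\ga/z}\zz_{E_\ga}$, one for each orbit. We call $E$ \emph{asymptotic} if $Y^{\pm1}$ are locally uniformly bounded as $z\to0$ with $\arg z$ near $\theta$.

\begin{lem}\label{L:asym}
\begin{enumerate}
\item[(a)] If $E$ is asymptotic, then $Y^{\pm1}$ are bounded for $\theta-\pi-\epsilon\le\arg z\le\theta+\epsilon$.
\item[(b)] If $E$ is asymptotic on a nonempty open subset of $U$, then it is so on $U$.
\item[(c)] If $E'$ is the orthogonalization of $E$ for $\theta'\in(\theta-\pi,\theta)$, then $E$ is asymptotic if and only if $E'$ is.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\eta$ be the Poincar\'e pairing. By \eqref{E:pair} and adaptedness,
\begin{equation}\label{E:jump}
Y(e^{-\pi i}z)^{\mathsf T}\,\eta\,Y(z)=1+O(e^{-c/|z|})\qquad(\arg z\text{ near }\theta).
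\end{equation}
By Proposition \ref{P:conv} and \eqref{E:pair}, both $Y$ and $Y^{-1}$ are $O(e^{C/|z|})$. By \eqref{E:jump}, boundedness near $\theta$ is equivalent to boundedness near $\theta-\pi$. The Phragm\'en--Lindel\"of principle now gives (a).

For (b), suppose that $E$ is asymptotic on a disc in $U$. By the three circles theorem, $Y^{\pm1}=O(e^{c/2|z|})$ in the sector of (a) on a larger disc. The gain in radius depends only on $c/C$.

The functions $Y(z)$ and $(Y(e^{-\pi i}z)^{\mathsf T}\eta)^{-1}$ live on two sectors that cover a punctured neighbourhood of $z=0$. By \eqref{E:jump} and its transpose, their differences on the overlaps are exponentially small. Subtracting the Cauchy--Heine integrals of the differences, which are bounded, we get a single-valued function of $z$. Its negative Laurent coefficients are holomorphic in the parameter and vanish on the smaller disc. Hence they vanish on the larger one, and (b) follows by iteration.

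For (c), Lemma \ref{L:orth}(a) shows that $Y^{-1}Y'$ and its inverse are bounded for $\arg z$ in a neighbourhood of $[\theta-\pi,\theta']$. Now use (a) and \eqref{E:jump}.
\end{proof}

The classical collection near $s=1$ is asymptotic, by \eqref{E:R}, Proposition \ref{P:conv} and Stirling's formula. At a crossing, the collections on the two sides are orthogonalizations of one collection adapted to a small positive direction. So every transported collection is asymptotic.

\begin{prop}\label{P:P1}
Every nontrivial $\C^*$-action on $\PP^1$ has trivial monodromy.
\end{prop}
\begin{proof}
Let $E$ and $E'$ be two transported collections at a generic point. The entries of $Y^{-1}Y'$ are finite sums of exponentials $e^{(f_\de-f_\ga)/z}$. They are bounded on a sector of opening greater than $\pi$, so only $\de=\ga$ occurs. Thus $[E'_\ga]=\pm[E_\ga]$.

An equivariant exceptional object on $\PP^1$ is a shift of a line bundle or of a cyclic torsion sheaf at a fixed point. It is determined up to shift by its class.
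\end{proof}

\subsection{The nonequivariant limit}

\begin{prop}\label{P:limit}
Suppose that the action has trivial monodromy. For almost every $\tau$, the transported collection near $(\tau,0)$ is a single collection $E$, which is adapted at $s=0$. Its orbit representatives form a full exceptional collection in $D^b(X)$ that satisfies \eqref{E:gamma} with $\vp=-\pi/2$.
\end{prop}
\begin{proof}
By Lemma \ref{L:ss} the eigenvalues $u_j$ are generically local coordinates. We may therefore assume that their differences, taken up to sign, are pairwise nonparallel, that none is real or imaginary, and that their real parts have irrational ratios. Near $s=0$ we have
$$f_\ga/s=-u_j/s+c_j(s)+m\qquad(m\in\Z),$$
with $c_j$ holomorphic.

Scale the $c_j$ to zero. In the plane of $1/s$ the collisions move by bounded amounts and stay near distinct rays, so far from the origin they never meet. Hence transport is also single-valued for the values $-u_j+ms$, when $s$ is small and lies in a sector containing these rays.

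For these values the crossings occur on the lines $\re s=\re(u_j-u_k)/m$, which are distinct. Each line contains one collision, and the loop around it mutates an adjacent pair twice. This double mutation is the Serre functor of the pair, or its inverse. It fixes both objects only if they are mutually orthogonal.

So the objects do not change as $s\to0^+$. If $\re u_j<\re u_k$, then every twist of $E_j$ eventually lies higher than $E_k$. Therefore $\mathrm{RHom}_X(E_j,E_k)=0$. We obtain a semiorthogonal decomposition of $D^b(X)$ into the categories of perfect modules over the algebras $A_j=\mathrm{RHom}_X(E_j,E_j)$.

The cohomology of $A_j$ is $\C$ in weight zero, and its other weights have one sign. If there were others, the one nearest to zero would survive in Hochschild homology, as in \cite{Ig}. This would give $\dim HH_*(A_j)>1$. But $\sum_j\dim HH_*(A_j)=\dim HH_*(X)=N$. Hence $A_j=\C$.

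So $E$ is adapted near $s=0$, for every scaling of the $c_j$, and it is the transported collection there. By Lemma \ref{L:asym}, $e^{u_j/z}\zz_{E_j}$ is bounded at $s=0$ on a sector of opening greater than $\pi$. Such a flat section is a multiple of the one with the asymptotics \eqref{E:gamma} \cite[\S2.5]{GGI}. By \eqref{E:pair} the multiple is $\pm1$, and a shift fixes the sign.
\end{proof}

\section{Doubly periodic braids}\label{S:sections}

Now let $T=\C^*\times\C^*$ and $2\pi i\la=(s,s\zeta)$. Parameters are pairs $(p,\zeta)$ with $p=(\tau,s)\in\cP$. Put $x_\ga=f_\ga/s$, so that
$$x_{\ga+\mu}=x_\ga+\mu_1+\zeta\mu_2.$$
A parameter is \emph{real} if $\zeta\in\R$. At a nonreal parameter the values of $f$ form a discrete doubly periodic set. The heights are then usually dense, and transport inside $D$ may need infinitely many mutations. We therefore record only the finite parts of a collection.

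Consider a finite set in the interior of a closed topological disc $\Delta$. A \emph{datum} on $\Delta$ assigns an exceptional collection to each distinguished system of paths, with Hurwitz moves acting by mutations. Data are taken up to dg equivalence of the category generated.

A datum restricts to a subdisc, by using a system in which the paths to the subdisc run together. Mutation through other objects and the full twist act by equivalences. So the restriction does not depend on this choice, and data do not depend on the base point.

A \emph{section} $\Phi$ on an open set of nonreal parameters assigns a datum to each parameter without collisions and each disc whose boundary avoids the values of $f$. We require compatibility with restriction and isotopy. By isotopy extension, a section at one parameter continues uniquely along paths that avoid collisions.

A section is \emph{harmless} if the following holds at every collision: on a small disc around a multiple value, the braid of any small loop of parameters fixes the objects of the collection.

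\begin{prop}\label{P:section}
A frame induces a harmless section on the nearby nonreal parameters. Its value at a generic parameter depends only on the adapted collection $E$. This value is unchanged when $E$ is replaced by its orthogonalization for $\theta'\in(\theta-\pi,\theta)$.
\end{prop}
\begin{proof}
Let $I$ be a finite union of blocks. Attaching $E_\ga$ to the ray $f_\ga+\R_+ie^{i\theta}$ gives a datum on $f(I)$. It is compatible with isotopy, because objects of different blocks cross only when they are orthogonal.

Let $\Delta$ be convex, and call $(\Delta+\R_+ie^{i\theta})\setminus\Delta$ its shadow. Slide the points in the shadow to low height. As in ($*$), we find that the restriction to $\Delta$ consists of the $E_\ga$ with $f_\ga\in\Delta$, taken in the quotient by the objects in the shadow.

Morphisms in this quotient are computed by a bar complex. They involve only those $\de$ with $\ga\prec\de\prec\ga'$ for some $f_\ga,f_{\ga'}\in\Delta$. There are finitely many such $\de$, since each step of a chain has finitely many choices and raises the height by at least a fixed amount. So the restriction stabilizes as $I$ grows, and this defines $\Phi$. It is harmless because the blocks are single-valued, and because colliding strands in different blocks are not related by $\prec$.

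For the last assertion, let $Q$ be a translate of the cone $\R_+ie^{i\theta}+\R_+ie^{i\theta'}$. Let $\Delta$ be a parallelogram in the corner of $Q$. By Lemma \ref{L:orth}(a), $E$ and $E'$ span the same subcategory over $Q$, and also over $Q\setminus\Delta$. Both data on $\Delta$ therefore live in the same quotient and have the same flag in direction $\theta'$. By ($*$) they are equal. Such parallelograms exhaust the plane.
\end{proof}

In particular the classical frames induce one harmless section on the classical nonreal parameters.

A \emph{real frame} is a frame at a real parameter with direction in $\arg s+(0,\pi/2)$. Along a chain from $\ga$ to a translate of $\ga$, the function $\re x$ strictly increases. This is a condition on finitely many simple cycles of orbits, so it persists at nearby parameters. Consequently only finitely many $\de\succ\ga$ have $\re x_\de$ below a given bound, and Lemma \ref{L:orth}(b) applies to any order that refines $\re x$.

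Two real frames \emph{agree} at a generic parameter if they have the same orthogonalization for $\re x$. By Proposition \ref{P:section} they then induce the same section.

\begin{lem}\label{L:unique}
If two real frames agree at one generic point of a connected open set on which both are defined, then they agree at all of them.
\end{lem}
\begin{proof}
Take a parameter without collisions, and orthogonalize a frame for the lexicographic order on $(\re x,\im x)$. Call the result $E^+$. This modifies each object only by objects of strictly smaller $\re x$. So at nearby generic points $E^+$ has the same orthogonalization as the frame.

By Lemma \ref{L:orth}(a), any one of these orthogonalizations determines $E^+$, and hence all the others. Finally, the complement of the countably many collision hypersurfaces is connected.
\end{proof}

\section{Proof of the localization theorem}

Assume the hypotheses of Theorem \ref{T:loc}. Fix $r$ so large that the parameters with $|s\zeta|$ near $r$ are classical. We call $p\in\cP$ \emph{good} if the following exist on a neighbourhood of the disc $\{p\}\times\{|s\zeta|\le r\}$:
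\begin{itemize}
\item a harmless section $\Phi$ on the nonreal parameters;
\item real frames at the real parameters, which agree locally and induce $\Phi$.
\end{itemize}
Both must be classical near the boundary of the disc. The good set is open. By Lemma \ref{L:unique}, these structures are unique when they exist.

\subsection{The first disc}

\begin{prop}\label{P:first}
There is a good point with $s=1$ whose frame at $\zeta=0$ is classical.
\end{prop}
\begin{proof}
We use the classical frames, except near the finitely many real points $\la_0$ at which a tangent weight vanishes. Let $A$ be the corresponding subtorus. Let $a$ be the parameter $s$ of Section \ref{S:circle} for the group $T/A$. It is a coordinate on our disc, and we must treat $|a|\le L^{-2}$.

For $\theta\in(0,\pi/3)$ and each component $Z$ of $X^A$, put
$$\sigma(\mu)=\re(2\pi ie^{-i\theta}\mu(\la_0)),\qquad c_Z=\re(e^{-i\theta}f_Z(\la_0)).$$
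If $\sigma(\omega_Z)\ne\sigma(\omega_{Z'})$, then $c_Z-c_{Z'}$, measured in periods of $\sigma(M)$, varies with $\theta$ at speed comparable to $L$. So we can choose $\theta_1$ and $\theta_2\ge\theta_1+1/2$ for which all these differences have distance at least $c$ from $\sigma(M)$. Here $c>0$ is independent of $L$.

By Lemma \ref{L:Z} we can perturb $\tau$ so that Proposition \ref{P:limit} applies to every $\tau_Z(\la_0)$, for both directions. Let $\Omega_j$ be the set of $a\ne0$ that make an angle of at least $1/5$ with the line $ie^{i\theta_j}\R$. Then $\Omega_1\cup\Omega_2$ is the punctured disc, and $\Omega_1$ contains its real points.

\smallskip\noindent\emph{Step 1: frames on $Z$.}
By hypothesis we have frames $G$ on $Z$, of direction close to $\theta_j$, on both halves of $\Omega_j$. On each half they extend to $a=0$ by Proposition \ref{P:limit}. We claim that the two extensions for $\theta_1$ coincide.

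On each sector of $\Omega_1\cap\Omega_2$, the collection for $\theta_1$ is the orthogonalization of the one for $\theta_2$. This holds at classical parameters. It is preserved at $\theta_1$-crossings by ($*$). It is preserved at $\theta_2$-crossings because these modify an object only by one of lower $\theta_1$-height. One half of $\Omega_2$ meets both halves of $\Omega_1$, and the claim follows.

\smallskip\noindent\emph{Step 2: their weights.}
We show that
\begin{equation}\label{E:weights}
f_\ga=f_Z+2\pi i\mu(\la)+O(1/L)
\end{equation}
for every weight $\mu$ of $G_\ga$ at a fixed point.

Work on $Z$ with $\tau_Z$ frozen, and move $a$ radially out to $|a|=L^{-2}$. On that circle the eigenvalues of $\cE$ are $O(1/L)$, so the same holds inside. By \eqref{E:df} we have $d(f/a)=\cE\,da/a^2$. So each $f/a$ travels a distance $O(1/(L|a|))$.

The largest and smallest heights in the support of a fixed object vary continuously under transport. Hence $G_\ga$ is built from classical objects whose values $f/a$ lie within $O(1/(L|a|))$ of its own. The weights of a classical object lie within $O(L)$ of its value $f/a$. Multiplying by $a$ gives \eqref{E:weights}. At $a=0$ it follows directly from the bound on $\cE$.

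\smallskip\noindent\emph{Step 3: frames on $X$.}
Put $E_\ga=\Psi G_\ga$, using Theorem \ref{T:window} for $\sigma$ and the $c_Z$. We check that this is a frame. Suppose that $\Hom^\bullet(E_\ga,E_\de)\ne0$. If $G_\ga$ and $G_\de$ lie on the same $Z$ and have the same $\sigma$-weight, we use that $\Psi$ is fully faithful.

Otherwise, by Theorem \ref{T:window} and the choice of $\theta_j$, the number $c_Z+m$ for $\de$ exceeds the one for $\ga$ by at least a fixed positive constant. We compare these numbers with the heights.

We have $c_Z=k\,\sigma(\omega_Z)+O(1)$ for an integer $k=O(L)$. After conjugation by the $k$th power of the ample line bundle, $\Psi$ is therefore one of finitely many functors independent of $L$. So the weights of $\Psi G$ lie within $O(L)$ of the convex hull of the weights of $G$.

By Theorem \ref{T:window}(a), applied to all generic linear functions, the convex hulls of the weights of $E_\ga$ and $E_\de$ meet. Since $\la-\la_0=O(L^{-2})$, equation \eqref{E:weights} shows that the difference of heights is within $O(1/L)$ of the difference of the numbers $c_Z+m$. It is therefore positive.

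\smallskip\noindent\emph{Step 4: gluing.}
These frames induce a harmless section on the nonreal part of each $\Omega_j$. For $|a|\ge L^{-2}/2$ the objects $G_\ga$ are classical, and the same estimates give $h_{\theta_j}(E_\ga)=y_{\theta_j}(\ga)$. By Lemma \ref{L:orth}(c), $E$ is classical there.

Each component of the nonreal part of $\Omega_1\cap\Omega_2$ reaches this annulus, so the two sections glue. At real points we use the frames for $\theta_1$. They agree across $a=0$ by Step 1.
\end{proof}

\subsection{Moving the disc}
Call $p\in\cP$ \emph{special} if some $(p,\zeta)$ lies on two components of the collision locus, or on a component that is not locally a graph over $\cP$. The special points lie in countably many complex submanifolds of positive codimension.

For fixed real $\zeta$ and strands in different orbits, $\im(x_\ga-x_\de)$ is a nonconstant function of $p$, by Lemma \ref{L:ss}. The real lines on which it vanishes along an interval have codimension at least two in the space of lines. Letting $\zeta$ vary, we see that almost every real line is \emph{admissible}: it has no special point, and for every real $\zeta$ these functions have isolated zeros on it.

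\begin{lem}\label{L:lift}
Let $\zeta$ be real, and let $[p_1,p_0]$ be a segment of an admissible line. Suppose that the $N$ orbits have distinct values of $\im x$ along $[p_1,p_0)\times\{\zeta\}$. Then a real frame at $(p_1,\zeta)$ continues to locally agreeing real frames along the whole segment, except that the collections in the blocks at $p_0$ may be multivalued.
\end{lem}
\begin{proof}
Number the orbits by increasing $\im x$. A block contains at most one strand of each orbit, so the given frame is a collection. It is ordered by $\re x_\ga(p_1)+k_j$, where $\ga$ lies in orbit $j$ and $k_1\le\dots\le k_N$.

We can increase $k_{j+1},\dots,k_N$ by any common amount. To do so, mutate each $E_\ga$ in the first $j$ orbits through those $E_\de$ in the later orbits that overtake it. Only finitely many of these have $\de\prec\ga$. The new objects have the required orthogonality to the later orbits. Morphisms from one of them to itself, or to a lower one, are unchanged. The $E_\de$ used have smaller $\re x$ than $E_\ga$, so the orthogonalization for $\re x$ near $(p_1,\zeta)$ is unchanged.

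We may thus assume that the gaps $k_{j+1}-k_j$ exceed twice the variation of $x$ on the segment. Now suppose that $\ga\prec\de$, and that the orbit of $\de$ is not later than that of $\ga$. Then $\re x_\de>\re x_\ga$ on the whole segment.

At each point of the segment, order the strands by $\re x$ and then by orbit number, and apply Lemma \ref{L:orth}(b). By the previous paragraph this modifies objects only by objects of strictly smaller $\re x$. Strands of one orbit with equal $x$ stay orthogonal. On $[p_1,p_0)$ the resulting collections are adapted to a direction slightly greater than $\arg s$, and they agree locally.

At $p_0$ there may be collisions between different orbits. Then $\zeta$ is irrational, because $p_0$ is not special, so the sets of strands with equal $x$ are finite. Take these sets as blocks. Their objects are ordered by $\im x$ near $[p_1,p_0)\times\{\zeta\}$, and we continue them from there by the crossing rule. By ($*$) the result agrees with the frames along the segment.
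\end{proof}

\begin{prop}\label{P:closed}
If an admissible line contains a good point, then all its points in $\cP$ are good.
\end{prop}
\begin{proof}
Suppose that the points of a segment $[p_1,p_0)$ are good. It suffices to extend $\Phi$ and the frames to a convex product neighbourhood $V\times U$ of each $(p_0,\zeta)$, compatibly with the given ones over the segment. Finitely many of these extensions then glue by unique continuation. Near the boundary of the disc we use the classical frames.

Let $\zeta$ be nonreal. The collision locus in $V\times U$ is empty or a graph over $V$. Its complement retracts to a slice over a good point, so $\Phi$ extends and remains harmless.

Let $\zeta$ be real. Shorten the segment and apply Lemma \ref{L:lift}. By Lemma \ref{L:unique} the new frames agree with the given ones before $p_0$. It remains to show that the blocks at $p_0$ are single-valued.

If some block has more than one element, then the collisions inside the blocks occur along a single graph $\zeta=\zeta(p)$. This function is nonconstant, since different orbits do not collide identically at fixed $\zeta$. The good set is open, so there is a good $p$, close to the segment and to $p_0$, for which $\zeta(p)$ is not real.

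Over $p$ the new frame induces a section on the half of $U$ that contains $\zeta(p)$, possibly multivalued around that point. One branch equals $\Phi$, so all of them do. Near $\zeta(p)$ its data on small discs are the collections in the blocks. Since $\Phi$ is harmless, the loop around $\zeta(p)$ fixes their objects. This loop generates the fundamental group of the complement of the graph.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:loc}]
Take a loop in $\cP$, based near the point of Proposition \ref{P:first}, that avoids the collisions for the first factor. Perturb it to a polygon with admissible sides. By Proposition \ref{P:closed} all its points are good.

The frames at $\zeta=0$ are unique, so they are single-valued along the polygon. Restrict their objects to the first factor. They start from the classical collection, and by ($*$) their orthogonalizations obey the crossing rule. Rotating from direction $\arg s$ to direction $0$ identifies this with the transport of Section \ref{S:circle}.
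\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let a torus act on a variety, and let $\xi_1$ be a cocharacter with finitely many fixed points. For a generic second cocharacter $\xi_2$, nonproportional tangent weights stay nonproportional on the plane of $\xi_1$ and $\xi_2$. The components that occur in Theorem \ref{T:loc} are then fixed components of subtori of codimension one.

First let $Z$ be GKM, with any $\C^*$-action with finitely many fixed points. A maximal torus of $\mathrm{Aut}(Z)$ containing this $\C^*$ contains a conjugate of the GKM torus. So the components in question are copies of $\PP^1$. By Proposition \ref{P:P1} and Theorem \ref{T:loc}, the action on $Z$ has trivial monodromy.

A second application of Theorem \ref{T:loc} gives a $\C^*$-action on $X$ with trivial monodromy. Part (1) is Proposition \ref{P:conv} and Lemma \ref{L:ss}. Proposition \ref{P:limit} gives part (2), and gives \eqref{E:gamma} for one pair $(\tau,\vp)$. As $(\tau,\vp)$ varies, the asymptotic basis changes by mutations \cite[\S4]{GGI}, and we apply the same mutations to the collection. This proves part (3).
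\end{proof}

\end{document}
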